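\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[text={6in,8.5in},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\CP{\mathbb{CP}}
\def\CPbar{\overline{\mathbb{CP}}{}^2}
\def\del{\partial}
\def\s{\mathfrak{s}}
\def\spinc{\operatorname{spin}^c}
\def\std{\mathrm{std}}
\def\Tr{\operatorname{Tr}}
\def\eps{\varepsilon}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{On the smooth structures of open four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every connected, orientable, open topological four-manifold has at least two non-diffeomorphic smooth structures. Nothing is assumed about its homology, its fundamental group or its ends. The main step is to embed the manifold topologically in a symplectic manifold that is exhausted by compact domains with convex boundary. For this we construct concave symplectic fillings with prescribed topology.
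\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected topological $4$-manifold that is open, meaning non-compact and without boundary. Quinn \cite{Quinn} proved that $M$ can always be smoothed. A basic question is whether the smooth structure can ever be unique up to diffeomorphism.

Most of what is known comes from restrictions on intersection forms. Donaldson's theorem \cite{Donaldson}, together with Freedman's work \cite{Freedman}, produces exotic structures on $\R^4$, and Taubes \cite{TaubesPeriodic} showed that there are uncountably many. Gompf \cite{Menagerie} extended this to punctured manifolds. Bi\v{z}aca and Etnyre \cite{BE} found infinitely many smoothings when $M$ has a collared end. Taylor \cite{Taylor} did so for a further large class of manifolds, using Furuta's $10/8$ inequality \cite{Furuta}. Manolescu \cite{Manolescu} proved a version of that inequality with boundary: if a smooth spin $4$-manifold bounded by a homology sphere $Y$ has intersection form $p(-E_8)\oplus q\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ with $q>0$, then
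\begin{equation}\label{eq:kappa}
q\geq p+1-\kappa(Y).
\end{equation}
To apply such results to an open manifold, one needs uniform control over its compact pieces, such as bounds on $q$ and $\kappa$. For a general $M$ no such control is available.

A second method, due to Gompf \cite{GompfStein, GompfGenera}, uses Stein structures and the adjunction inequality. It allows infinite topology, and it gives exotic smoothings of all interiors of $2$-handlebodies. However, a Stein surface has no $3$-handles, and the method covers only some of the manifolds that need them. The general question is left open in \cite{GompfGenera}, and to our knowledge it has remained open since.

We answer it for all orientable manifolds.

\begin{theorem}\label{thm:main}
Every connected, orientable, open topological $4$-manifold $M$ admits at least two non-diffeomorphic smooth structures. More precisely, if $M$ has at least $e$ ends, then it admits at least $e+1$.
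\end{theorem}

The theorem applies, for example, to every contractible open $4$-manifold, and to every infinite connected sum of closed oriented $4$-manifolds.

It is easy to find a smoothing of $M$ that contains a given compact piece of an exotic $\R^4$. The difficulty is to find one that does not. We obtain it from the following result, which says that the restriction on $3$-handles disappears if Stein domains are replaced by symplectic ones.

\begin{theorem}\label{thm:embed}
Let $M$ be a connected, oriented, open topological $4$-manifold. There is a symplectic $4$-manifold $X$ such that:
\begin{enumerate}
\item[(i)] $X$ is an increasing union of compact, connected domains with non-empty convex boundary;
\item[(ii)] $X$ is homeomorphic to the connected sum of $M$ with a locally finite family of copies of $\CP^2$ and $\CPbar$;
\item[(iii)] $M$ is homeomorphic to an open subset of $X$.
\end{enumerate}
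The homeomorphisms preserve orientations.
\end{theorem}

To build $X$, we cut $M$ into compact pieces along $3$-manifolds. Each $3$-manifold is replaced by a symplectic manifold with two convex boundary components. Each piece is then replaced using our third result.

\begin{theorem}\label{thm:cap}
Let $W$ be a compact, connected, oriented, smooth $4$-manifold with non-empty boundary $-Y$. Let $\alpha$ be a positive contact form on $Y$ whose $\spinc$ structure extends over $W$. Then there is a compact symplectic manifold with concave boundary $(Y,\alpha)$ that is homeomorphic, relative to the boundary, to $W\# a\CP^2\# b\CPbar$ for some $a,b\geq0$.
\end{theorem}

Concave fillings of contact $3$-manifolds always exist \cite{EH1, Gay}. The content of Theorem~\ref{thm:cap} is that one can prescribe the fundamental group $\pi$ of the filling, together with its bordism class over $B\pi$. The usual way to make a monodromy positive is to add Dehn twists along arbitrary curves, and this kills $\pi$. We use only curves that are already trivial in $\pi$.

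Several ideas in the proof come from earlier work. Achiral Lefschetz presentations of $4$-manifolds are due to Etnyre and Fuller \cite{EF}; see also \cite{Baykur}. Cancelling negative twists against a positive relation is a device from \cite{AO, Eliashberg04}. Symplectic manifolds with two convex boundary components were discovered by McDuff \cite{McDuff}. Ours start from a surface bundle times an interval, as in \cite{KM}, and the bundle comes from a null-homotopic fibered knot, as in \cite{BW}. For closed manifolds, Gompf \cite{GompfSum} realized all finitely presented groups symplectically, and Fine and Panov \cite{FP} showed that every oriented $4$-manifold is dominated by a symplectic one. The final obstruction, Proposition~\ref{prop:obstruction}, is a variant of arguments in \cite{MMP, IMT}.

We should also say what is not proved. We do not treat non-orientable manifolds. When $M$ has finitely many ends, we do not obtain infinitely many smoothings. Finally, our results give no improvement of \eqref{eq:kappa} and no information on the $11/8$ conjecture.

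Section~\ref{sec:background} collects the known results that we use. Section~\ref{sec:relations} constructs the positive relations. Theorem~\ref{thm:cap} is proved in Section~\ref{sec:caps}, and Theorems~\ref{thm:main} and~\ref{thm:embed} in Section~\ref{sec:open}.

\section{Background}\label{sec:background}

From now on manifolds are oriented, and embeddings preserve orientations.

\subsection{Four-manifolds}
A \emph{stabilization} of a connected $4$-manifold is its connected sum with finitely many copies of $\CP^2$ and $\CPbar$. Let $W_0$ and $W_1$ be compact, connected, smooth $4$-manifolds with the same boundary. We call them \emph{stably diffeomorphic} if they have stabilizations that are diffeomorphic relative to the boundary.

\begin{fact}[Kreck]\label{fact:kreck}
Suppose that maps $W_i\to B\pi$ induce isomorphisms on fundamental groups and agree on the boundary. If $W_0\cup-W_1$ represents zero in $H_4(B\pi;\Z)$, then $W_0$ and $W_1$ are stably diffeomorphic.
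\end{fact}

Indeed, after stabilizing we may assume that both manifolds have a $\CP^2$ summand and that their signatures agree. Their maps to $BSO\times B\pi$ are then $2$-connected, and their union vanishes in $\Omega_4(B\pi)\cong\Z\oplus H_4(B\pi;\Z)$. By \cite[Theorem 2]{Kreck}, they become diffeomorphic relative to the boundary after adding copies of $S^2\times S^2$. Finally, $\CP^2\#(S^2\times S^2)\cong2\CP^2\#\CPbar$.

In particular, a closed, simply connected, smooth $4$-manifold is stably diffeomorphic to $S^4$.

\begin{fact}[\cite{Freedman, Boyer}]\label{fact:freedman}
Two compact, simply connected, smooth $4$-manifolds with the same homology sphere as boundary and isomorphic intersection forms are homeomorphic relative to the boundary.
\end{fact}

\begin{fact}[{\cite{Quinn}, \cite[Section 8.2]{FQ}}]\label{fact:quinn}
A connected, non-compact topological $4$-manifold has a smooth structure extending any given one on its boundary.
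\end{fact}

\begin{fact}[Teichner and Vogt]\label{fact:spinc}
Every smooth oriented $4$-manifold, compact or not, has a $\spinc$ structure.
\end{fact}

We recall the argument. The map $\operatorname{Ext}(H_1,\Z)\to\operatorname{Ext}(H_1,\Z/2)$ is onto, so it suffices to lift the homomorphism $w_2:H_2\to\Z/2$ to $\Z$. This homomorphism is $x\mapsto x\cdot x$, and it factors through the quotient of $H_2$ by the radical of the intersection form. That quotient is a countable subgroup of a product of copies of $\Z$. By Specker's theorem it is free, so the lift exists.

\subsection{Contact boundaries}
Contact structures are positive and cooriented. Let $Y$ be a union of boundary components of a symplectic $4$-manifold $(V,\omega)$, with the boundary orientation. It is \emph{convex} if $\omega|_Y=d\alpha$ for a contact form $\alpha$. It is \emph{weakly convex} if $\omega$ is positive on some contact structure on $Y$. If $\omega|_Y=d\alpha$ for a contact form $\alpha$ on $-Y$, we say that $V$ has \emph{concave} boundary $(-Y,\alpha)$.

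A convex and a concave boundary with the same contact form can be glued. If only the contact structures agree, they can be glued after rescaling the concave side and inserting part of a symplectization.

A cooriented plane field $\xi$ on $Y$ determines a $\spinc$ structure $\s_\xi$, which we also view as living on a collar of $Y$. If a symplectic form on the collar is positive on $\xi$, then its canonical $\spinc$ structure is $\s_\xi$.

\begin{fact}[\cite{Weinstein, EH2}]\label{fact:handles}
One can attach symplectic $1$-handles to a convex boundary. One can also attach a symplectic $2$-handle along any Legendrian knot, with framing one less than the contact framing. The new boundary is convex. If $2$-handles are attached to a weakly convex boundary, the result is weakly convex. We call all of these \emph{Weinstein handles}.
\end{fact}

\begin{fact}[{\cite[Proposition 4.1]{Eliashberg04}}]\label{fact:exact}
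If $\omega$ is exact on a weakly convex boundary component, then it can be modified near that component to make it convex, with the same contact structure.
\end{fact}

\begin{fact}[\cite{EH1, Gay}]\label{fact:close}
A compact symplectic $4$-manifold with convex boundary embeds in a closed symplectic $4$-manifold.
\end{fact}

\begin{fact}[\cite{Eliashberg89, DG}]\label{fact:ot}
On a closed $3$-manifold, every homotopy class of plane fields contains an overtwisted contact structure, unique up to isotopy. Any two contact structures on $S^3$ are related by contact $(\pm1)$-surgeries on a Legendrian link.
\end{fact}

\subsection{Open books}
Let $F$ be a compact, connected surface with non-empty boundary. All curves on $F$ are simple and closed. We write $t_c$ for the right-handed Dehn twist along $c$. Given a word $w=t_{c_1}^{\eps_1}\cdots t_{c_n}^{\eps_n}$ with $\eps_i=\pm1$, let $L(F,w)$ be the corresponding achiral Lefschetz fibration over the disk. It is obtained from $F\times D^2$ by attaching $2$-handles along the $c_i$, on consecutive pages, with framings $-\eps_i$ relative to the page. Its boundary is the open book $(F,w)$, and
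\[
\pi_1(L(F,w))=\pi_1(F)/\nc{c_1,\dots,c_n}.
\]
A word is \emph{positive} if all $\eps_i=1$.

\begin{fact}[Giroux \cite{Giroux}; see also \cite{Etnyre, BHH, LV}]\label{fact:giroux}
Every open book supports a contact structure, unique up to isotopy. Every contact structure on a closed, connected $3$-manifold is supported by an open book. Any two such open books have a common positive stabilization.
\end{fact}

\begin{fact}[\cite{Etnyre}]\label{fact:page}
Every Legendrian link lies on a page of some supporting open book, so that its components are homologically non-trivial in the page and the contact and page framings agree. Contact $(\mp1)$-surgery on such a component $c$ composes the monodromy with $t_c^{\pm1}$. Conversely, every non-separating curve on a page can be made Legendrian in this way.
\end{fact}

\begin{fact}[\cite{Etnyre}]\label{fact:onehandle}
Let $(F,\phi)$ support $(Y,\xi)$, and let $F'$ be obtained from $F$ by attaching $1$-handles. Extend $\phi$ by the identity. Then there is a cobordism $U'$, made of Weinstein $1$-handles, from $(Y,\xi)$ to the contact manifold supported by $(F',\phi)$.
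\end{fact}

Note that $U'\simeq Y\cup_FF'$, so a retraction $F'\to F$ gives a retraction $U'\to Y$. If $\phi$ is given by a word $w$, then $L(F',w)=L(F,w)\cup U'$.

\begin{fact}[{\cite[Theorem 1.1]{Eliashberg04}}]\label{fact:binding}
Attach a $2$-handle to $Y\times[0,1]$ along the connected binding of a supporting open book, with the page framing. The outgoing boundary is a surface bundle over $S^1$. The cobordism has a symplectic form that is concave along $Y$ and positive on the fibers of the bundle.
\end{fact}

\section{Positive relations}\label{sec:relations}

Let $\rho$ be a homomorphism defined on the fundamental group of a surface. A curve is \emph{$\rho$-trivial} if its class lies in $\ker\rho$. It is \emph{$\rho$-good} if it is $\rho$-trivial and meets some other $\rho$-trivial curve transversely in exactly one point. A Dehn twist along a $\rho$-trivial curve preserves $\rho$, so it takes $\rho$-trivial curves to $\rho$-trivial curves.

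\subsection{Enlarging the page}

\begin{lemma}\label{lem:enlarge}
Let $c_1,\dots,c_n$ be homologically non-trivial curves in $F$. For every sufficiently large $g$ there is a surface $F'$ of genus $g$ with connected boundary, obtained from $F$ by attaching $1$-handles, and a retraction $\rho:F'\to F$, such that:
\begin{enumerate}
\item[(i)] $\del F'$ is $\rho$-trivial;
\item[(ii)] each $c_i$ meets a $\rho$-good curve $d_i$ transversely in exactly one point.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose properly embedded arcs $a_i$, with distinct endpoints, such that $a_i$ meets $c_i$ once. Attach a band at the endpoints of $a_i$. Its core closes $a_i$ up to a curve $d_i$. Attach a second band at the endpoints of the cocore of the first. Its core closes that cocore up to a curve $e_i$, which meets $d_i$ once. Call the resulting surface $F_1$. Retract each second band onto the corresponding cocore, and then each first band onto $a_i$. This gives a retraction $F_1\to F$ under which $d_i$ and $e_i$ are null-homotopic.

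Now double $F_1$ along its boundary, add tori by connected sum in the mirror half until the genus is $g$, and remove an open disk from the mirror half. This is $F'$. Define $\rho$ by filling in the disk, pinching the added tori, folding the double onto $F_1$, and retracting to $F$. Properties (i) and (ii) are clear. After shrinking $F$ slightly, its complement in $F'$ is connected and contains $\del F'$. Hence $F'$ is obtained from $F$ by attaching $1$-handles.
\end{proof}

\subsection{Relators}
Let $F'$ have genus $g\geq2$ and connected boundary. Let $\Sigma$ be the closed surface obtained by capping it with a disk, and let $t_\del$ be the boundary twist, which is central in the mapping class group of $F'$. A \emph{relator} is a positive word $t_{b_1}\cdots t_{b_m}$ that equals $t_\del$ in this group, such that the $b_j$ are non-separating and $\pi_1(\Sigma)/\nc{b_1,\dots,b_m}$ is the fundamental group of a closed surface of positive genus. Cyclic permutations of relators, and images of relators under diffeomorphisms, are again relators.

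\begin{lemma}\label{lem:relator}
Let $\Phi$ be a free group of rank $r\geq1$. There are arbitrarily large $g$ for which the following holds. If $\rho:\pi_1(F')\to\Phi$ is an epimorphism and $\del F'$ is $\rho$-trivial, then:
\begin{enumerate}
\item[(a)] $\ker\rho$ is normally generated by finitely many $\rho$-good curves;
\item[(b)] for every $\rho$-good curve $d$, there is a relator that begins with $t_d$ and involves only $\rho$-trivial curves.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classification of Grigorchuk, Kurchanov and Zieschang \cite{GKZ}: any two epimorphisms from the fundamental group of a closed orientable surface onto $\Phi$ differ by automorphisms of the source and the target. In the standard example, the generators $x_1,y_1,x_2,y_2,\dots$ are mapped so that $x_1,\dots,x_r$ go to a basis and all the others go to $1$. Its kernel is preserved by a reflection of the surface. Therefore any two kernels are related by an orientation-preserving diffeomorphism.

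(a) Take $g>r$ and put $\rho$ in standard form. Its kernel is normally generated by $y_1,\dots,y_r$ and by the $x_j,y_j$ with $j>r$. The curves with $j>r$ are good. For $i\leq r$, replace $y_i$ by a band sum of $y_i$ and $x_g$ that meets $y_g$ once. This curve is good, and the normal closure is unchanged.

(b) We first construct one example. Let $C$ be a complex curve of genus $r$, and let $\mathcal L$ be a high power of an ample line bundle on $C\times\CP^1$. Sections of $\mathcal L$ can have any prescribed $3$-jet at a point, so some section $s_0$ defines a curve with an ordinary cusp. Choose $s_1$ non-vanishing at the cusp, and perturb the pencil spanned by $s_0$ and $s_1$ to a Lefschetz pencil. Near the cusp this perturbation splits an $A_2$ singularity into two nodes. Hence we can choose a distinguished system of vanishing cycles in which two of them meet exactly once. The homology classes of all the vanishing cycles are conjugate up to sign under the monodromy \cite[Chapter 3]{Voisin}, so all are non-separating.

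Blow up the base points. An exceptional sphere is a section of square $-1$, so the vanishing cycles give a positive word equal to $t_\del$ on the fiber minus a disk. The quotient of $\pi_1(\Sigma)$ by the vanishing cycles is $\pi_1(C\times\CP^1)=\pi_1(C)$. Thus this word is a relator $R_0$. The genus $g$ of the fiber tends to infinity with the power of the line bundle.

Compose $\pi_1(F')\to\pi_1(C)$ with an epimorphism onto $\Phi$, and call the result $\rho_0$. All curves in $R_0$ are $\rho_0$-trivial, and one of them, say $d_0$, is $\rho_0$-good.

Now let $\rho$ and $d$ be given. A neighborhood of $d$ and its dual curve is a one-holed torus $H$ on which $\rho$ is trivial. Similarly we get $H_0\supset d_0$ for $\rho_0$. Replace $H$ by a disk and cap off $\del F'$. Then $\rho$ descends to an epimorphism defined on a closed surface of genus $g-1$. Do the same for $H_0$ and $\rho_0$. By the classification, an orientation-preserving diffeomorphism matches the two kernels. After an isotopy it also matches the two pairs of disks. Extend it over $H_0\to H$ so that $d_0$ goes to $d$. We obtain a diffeomorphism of $F'$ that takes $\ker\rho_0$ to $\ker\rho$ and $d_0$ to $d$. A cyclic permutation of the image of $R_0$ is the required relator.
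\end{proof}

\subsection{Homology classes of words}
Fix a homomorphism $f:\pi_1(\Sigma)\to\pi$. Call a word $v$ \emph{closed} if it involves only non-separating $f$-trivial curves in $F'$, and equals $t_\del^k$ for some $k$. A closed word defines an achiral Lefschetz fibration over $S^2$ with fiber $\Sigma$ and a section:
\[
Z(v)=L(F',v)\cup\nu_k .
\]
Here $\nu_k\simeq\Sigma\vee S^2$ is a neighborhood of the union of a fiber and the section. The group $\pi_1(Z(v))$ is the quotient of $\pi_1(\Sigma)$ by the curves in $v$. Hence $f$ induces a map $Z(v)\to B\pi$. Let
\[
[v]\in H_4(B\pi;\Z)
\]
be the image of the fundamental class.

\begin{lemma}\label{lem:class}
$(a)$ We have $[v]=0$ if the closed word $v$ is empty, is of the form $t_c^{\pm1}t_c^{\mp1}$, or is a relator.

$(b)$ If $v$ is obtained by inserting a closed word $v_2$ at any place in a closed word $v_1$, then $[v]=[v_1]+[v_2]$.
\end{lemma}

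\begin{proof}
In (a), the group $\pi_1(Z(v))$ is a surface group, or the free product of a surface group with $\Z$. Its fourth homology vanishes, and the map to $B\pi$ factors through its classifying space.

In (b), $Z(v)$ is the fiber sum of $Z(v_1)$ and $Z(v_2)$. Attaching $\Sigma\times D^2\times[0,1]$ to $(Z(v_1)\sqcup Z(v_2))\times[0,1]$ gives a bordism from the disjoint union to the fiber sum. The two maps to $B\pi$ induce the same homomorphism $f$ on the fiber, so they extend over this bordism.
\end{proof}

We can now make any word positive without changing the group that it presents.

\begin{proposition}\label{prop:positive}
Suppose that $F$ is not a disk. Let $w$ be a word in twists along homologically non-trivial curves $c_1,\dots,c_n\subset F$, and let $\pi=\pi_1(F)/\nc{c_1,\dots,c_n}$. Then there are $F'$ and $\rho$ as in Lemma~\ref{lem:enlarge}, and a positive word $p$ on $F'$, with the following properties. Let $f:\pi_1(F')\to\pi$ be induced by $\rho$.
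\begin{enumerate}
\item[(i)] The word $wp$ is closed, and equals $t_\del^k$ for some $k\geq1$.
\item[(ii)] The curves in $p$ normally generate $\ker f$.
\item[(iii)] We have $[wp]=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:enlarge}, choosing $g$ so that Lemma~\ref{lem:relator} holds for $\Phi=\pi_1(F)$. Since $\del F'$ is $\rho$-trivial, $f$ descends to $\pi_1(\Sigma)$. Each $c_i$ meets $d_i$ once, so it is non-separating in $F'$. Moreover, a product of $t_{c_i}$ and $t_{d_i}$ takes $d_i$ to $c_i$. Both curves are $f$-trivial. Applying this product to a relator that begins with $t_{d_i}$, we get a relator $R_i$ that begins with $t_{c_i}$ and involves only $f$-trivial curves.

Start with the word $w^{-1}$. After each negative letter $t_{c_i}^{-1}$, insert $R_i$ and cancel the pair $t_{c_i}^{-1}t_{c_i}$. At the end of the word, append all the $R_i$. Append also one relator from Lemma~\ref{lem:relator}(b) for each of the normal generators in Lemma~\ref{lem:relator}(a). The result is a positive word $p$.

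Property (i) holds because $t_\del$ is central. Property (ii) holds because $\ker f$ is normally generated by $\ker\rho$ and the $c_i$. Finally, $wp$ is obtained from the empty word by inserting relators, and by inserting and deleting cancelling pairs. So (iii) follows from Lemma~\ref{lem:class}.
\end{proof}

\section{Concave fillings with prescribed topology}\label{sec:caps}

Throughout this section $W$, $Y$ and $\alpha$ are as in Theorem~\ref{thm:cap}. We set $\xi=\ker\alpha$, and let $\s$ be an extension of $\s_\xi$ over $W$.

\subsection{An achiral presentation}

\begin{proposition}\label{prop:achiral}
There exist:
\begin{itemize}
\item a cobordism $U$, made of Weinstein $1$-handles, from $(Y,\alpha)$ to a connected contact manifold $(Y_1,\xi_1)$;
\item an open book $(F,w)$ supporting $\xi_1$, where $F$ is not a disk and $w$ is a word in twists along homologically non-trivial curves;
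\item a closed, simply connected $4$-manifold $Q$,
\end{itemize}
such that $W\#Q$ is diffeomorphic to $U\cup_{Y_1}-L(F,w)$ relative to $Y$.
\end{proposition}

\begin{proof}
Choose a handle decomposition of $W$ relative to $Y$, with no $0$-handles and one $4$-handle. Write $W=U\cup W_2\cup W_3$, where $U$ consists of the $1$-handles, $W_2$ of the $2$-handles, and $W_3$ of the rest. The cobordism $W_2$ goes from a connected manifold $Y_1$ to a connected sum $Y_2$ of copies of $S^1\times S^2$. The manifold $W_3$ is a $1$-handlebody. Make the handles of $U$ Weinstein, and let $\xi_1$ be the resulting contact structure on $Y_1$. Since $H^2(U,Y)=0$, we have $\s|_{Y_1}=\s_{\xi_1}$.

We claim that contact $(\pm1)$-surgery on some Legendrian link $\Lambda\subset(Y_1,\xi_1)$ produces $(Y_2,\xi_\std)$, with trace $W_2\#Q$ for some closed, simply connected $Q$. We do this in three steps.

First, by Fact~\ref{fact:ot}, surgeries inside a ball replace $\xi_1$ by its connected sum with an overtwisted structure on $S^3$. This does not change the $\spinc$ structure.

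Second, make the attaching link of $W_2$ Legendrian in the complement of an overtwisted disk. Its components can then be both stabilized and destabilized, with either sign, while keeping an overtwisted disk in the complement; see \cite[Chapter 7]{CE}. Thus we can arrange that the handles of $W_2$ are Weinstein. Stabilizing a component with one sign and destabilizing it with the other preserves the contact framing. It changes the rotation number by $\pm2$, and hence changes the canonical $\spinc$ structure of $W_2$ by $\pm$ the class dual to the cocore of that handle. These classes generate $H^2(W_2,Y_1)$. So we can also arrange that the canonical $\spinc$ structure is $\s|_{W_2}$. We obtain an overtwisted structure $\xi_2$ on $Y_2$ whose $\spinc$ structure extends over $W_3$. There is only one such $\spinc$ structure, and it is that of $\xi_\std$.

Third, $\xi_2$ and $\xi_\std$ are now homotopic outside a ball. By Fact~\ref{fact:ot}, $\xi_2$ is isotopic to the connected sum of $\xi_\std$ with an overtwisted structure on $S^3$. Further surgeries inside a ball turn it into $\xi_\std$.

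Each Legendrian link can be pushed off the solid tori glued in before it, so all these surgeries take place on a single link $\Lambda\subset Y_1$. The first and third steps change the trace by connected sum with closed, simply connected manifolds. This proves the claim.

Put $\Lambda$ on a page of an open book $(F,\phi)$ supporting $\xi_1$, as in Fact~\ref{fact:page}. Then $(F,\phi v)$ supports $\xi_\std$, where $v$ is a word in twists along the components of $\Lambda$. The structure $\xi_\std$ is also supported by an open book with trivial monodromy. By Fact~\ref{fact:giroux}, some positive stabilization of $(F,\phi v)$ is a positive stabilization of that one. We may assume that its page is not a disk.

A positive stabilization adds a $1$-handle to the page, and composes the monodromy on the left with a twist along a curve that crosses the new handle once. This operation makes sense for any monodromy. So we can perform the same stabilizations on $(F,\phi)$, without changing $\xi_1$ or the framed link $\Lambda$. Keeping the same notation, we now have
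\[
\phi v=v_0,
\]
where $v_0$ is the product of the twists used to stabilize the trivial open book. All curves in $v$ and $v_0$ are homologically non-trivial in $F$.

Let $w=v_0v^{-1}$, which represents $\phi$. The manifold $L(F,v_0)$ is a $1$-handlebody, because each of its $2$-handles cancels a $1$-handle. The remaining handles of $L(F,w)$ form the trace of the surgery on $\Lambda$, turned upside down and with reversed orientation. Therefore $-L(F,w)$ is $W_2\#Q$ with a $1$-handlebody attached along $Y_2$. By \cite{LP}, the result does not depend on the attaching diffeomorphism, so it is $(W_2\#Q)\cup W_3$.
\end{proof}

\subsection{A cap for boundary twists}

\begin{lemma}\label{lem:twistcap}
For $k\geq1$, the contact manifold supported by $(F',t_\del^k)$ is the concave boundary of a compact symplectic manifold $C_k$. The inclusion of a page induces an isomorphism $\pi_1(F')/\nc{\del F'}\cong\pi_1(C_k)$.
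\end{lemma}

\begin{proof}
Take coordinates $(r,s)\in(1-\eps,1]\times\R/\Z$ on a collar of $\del F'$. Choose a $1$-form $\lambda$ on $F'$ with $d\lambda>0$ and $\lambda=(r/k)\,ds$ on the collar. On $F'\times\R/\Z$ consider the contact form $\beta=d\theta+\lambda$. Near the boundary we have $\beta(\del_\theta-k\del_s)=1-r$. We can therefore collapse the orbits of $\del_\theta-k\del_s$ in the boundary to obtain a closed contact manifold \cite{LermanContact}.

The function $\theta$ defines an open book on it, with page $F'$ and monodromy $t_\del^k$. The Reeb field $\del_\theta$ is positively transverse to the pages and positively tangent to the binding, so this open book supports $\ker\beta$. The Reeb flow is a circle action with orbit space $\Sigma$. It is free away from the binding, where the stabilizer is $\Z/k$.

Take the symplectic cut \cite{LermanCut} of the symplectization along this action, and keep the part above a fixed level. This is a compact symplectic orbifold with concave boundary. Its underlying space is the mapping cylinder of the orbit map to $\Sigma$. It has at most one singular point, an isolated cyclic quotient singularity. Resolve that point symplectically \cite{CFM} to obtain $C_k$. The resolution replaces a cone by a simply connected manifold, so $\pi_1(C_k)=\pi_1(\Sigma)$.
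\end{proof}

\subsection{Proof of the realization theorem}

\begin{proposition}\label{prop:stable}
There is a compact symplectic manifold $V$, with concave boundary $(Y,\alpha)$, that is stably diffeomorphic to $W$.
\end{proposition}

\begin{proof}
Write $W\#Q=U\cup-L(F,w)$ as in Proposition~\ref{prop:achiral}. Seen from $Y_1$, the cobordism $U$ consists of $3$-handles. Hence
\[
\pi:=\pi_1(W)=\pi_1(L(F,w))=\pi_1(F)/\nc{c_1,\dots,c_n},
\]
where the $c_i$ are the curves in $w$. Fix a classifying map $u:W\#Q\to B\pi$.

Let $F'$, $\rho$, $f$, $p$ and $k$ be given by Proposition~\ref{prop:positive}. Let $U'$ be the Weinstein cobordism from $(F,w)$ to $(F',w)$ in Fact~\ref{fact:onehandle}. The curves in $p$ are non-separating. By Fact~\ref{fact:page}, the corresponding $2$-handles form a Weinstein cobordism $T$ from $(F',w)$ to $(F',wp)=(F',t_\del^k)$. Define
\[
V=U\cup U'\cup T\cup C_k .
\]
This is a symplectic manifold with concave boundary $(Y,\alpha)$.

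Extend $u|_U$ over $U'$ using the retraction $\rho$, so that it induces $f$ on the page $F'$. It extends over $T$ because the curves in $p$ are $f$-trivial. It extends over $C_k$ because $\del F'$ is $f$-trivial.

The group $\pi_1(F')$ surjects onto the fundamental group of the open book $(F',w)$, and hence onto $\pi_1(U\cup U'\cup T)$. By Lemma~\ref{lem:twistcap} it also surjects onto $\pi_1(V)$. The curves in $p$ die in $V$, and they normally generate $\ker f$. So $V\to B\pi$ induces an isomorphism on fundamental groups.

The manifolds $V$ and $W\#Q$ share the piece $U$, with the same map to $B\pi$. Thus $V\cup-(W\#Q)$ represents the same class in $H_4(B\pi;\Z)$ as
\[
L(F,w)\cup U'\cup T\cup C_k=L(F',wp)\cup C_k .
\]
This class differs from $[wp]$ by the class of $C_k\cup-\nu_k$. The latter manifold has fundamental group $\pi_1(\Sigma)$, so its class vanishes. We also know that $[wp]=0$. By Fact~\ref{fact:kreck}, $V$ is stably diffeomorphic to $W\#Q$, and hence to $W$.
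\end{proof}

It remains to realize the stabilizations symplectically. This is possible after passing to homeomorphisms.

\begin{lemma}\label{lem:nucleus}
There are compact, simply connected symplectic manifolds $N_m$, for $m\geq0$, which have the same homology sphere with the same contact form as convex boundary, such that $N_m$ is homeomorphic to $N_0\#2m\CP^2\#10m\CPbar$ relative to the boundary.
\end{lemma}

\begin{proof}
Start with the cotangent disk bundle of the torus. Attach Weinstein $2$-handles along conormal lifts of two curves that generate the homology of the torus, and along a cotangent circle disjoint from them. Call the result $N$. The three attaching circles generate the fundamental group of the boundary $3$-torus, so $N$ and the complement of the zero section in $N$ are simply connected. The group $H_2(N)$ is generated by the zero section, which has square zero, and a sphere that meets it once. Thus the intersection form is unimodular, with $b^+=b^-=1$.

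The zero section is Lagrangian and has a dual class. By a perturbation of the symplectic form supported in the interior, we can make it symplectic \cite[Lemma 1.6]{GompfSum}. Let $N_0$ be the blow-up of $N$ at a point off this torus. For $m\geq1$, let $N_m$ be the symplectic sum \cite{GompfSum} of $N_0$ with the elliptic surface $E(m)$, along the torus and a regular fiber. It is simply connected. Additivity of the Euler characteristic and the signature gives $b^+=2m+1$ and $b^-=10m+2$. The intersection form is odd and indefinite, so it is determined by these numbers. Now apply Fact~\ref{fact:freedman}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Apply Proposition~\ref{prop:stable} to $W\#(-N_0)$, whose boundary is $-(Y\sqcup\del N_0)$. The $\spinc$ hypothesis holds because $\del N_0$ is a homology sphere. Let $V'$ be the resulting concave filling, and set $V_m=V'\cup N_m$. Each $V_m$ is symplectic, with concave boundary $(Y,\alpha)$.

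The manifold $V_0$ is stably diffeomorphic to the connected sum of $W$ with the double of $N_0$, and hence to $W$. By Lemma~\ref{lem:nucleus}, $V_m$ is homeomorphic to $V_0\#2m\CP^2\#10m\CPbar$ relative to $Y$. For large $m$, this is diffeomorphic to a stabilization of $W$.
\end{proof}

\section{Open four-manifolds}\label{sec:open}

\subsection{Symplectic collars}

\begin{proposition}\label{prop:collar}
Let $Y$ be a closed, connected $3$-manifold, and $\s$ a $\spinc$ structure on $Y\times[0,1]$. Some stabilization $A$ of $Y\times[0,1]$ has a decomposition
\[
A=A^-\cup S\cup A^+
\]
into three consecutive cobordisms between connected $3$-manifolds, with all three pieces connected, such that:
\begin{enumerate}
\item[(i)] $S$ is symplectic, and both of its boundary components are convex;
\item[(ii)] $A$ has a $\spinc$ structure that agrees with $\s$ near $\del A$ and with the canonical one on $S$.
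\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=\pi_1(Y)$, and fix a classifying map $Y\to BG$. By Fact~\ref{fact:ot} there is a contact structure $\xi$ with $\s_\xi=\s$. Choose a supporting open book $(F,\phi)$, and enlarge $F$ to $F'$ by Lemma~\ref{lem:enlarge}, with no curves $c_i$. The cobordism $U'$ of Fact~\ref{fact:onehandle} retracts to $Y$, so it maps to $BG$. The binding of $(F',\phi)$ is null-homotopic in $BG$.

Attach the handle of Fact~\ref{fact:binding} along this binding. We get a $\spinc$ bordism over $BG$ from $(Y,\s)$ to a surface bundle $\theta:P\to S^1$, where $P$ carries the $\spinc$ structure of the plane field tangent to the fibers. The map $\pi_1(P)\to G$ is onto. The core of the surgery solid torus is a section $\gamma\subset P$. It is isotopic to a meridian of the binding, so it is null-homotopic in $BG$.

By Thurston's argument \cite{Thurston}, the class Poincar\'e dual to $\gamma$ is represented by a closed $2$-form $\Omega$ that is positive on the fibers. The form $\omega=\Omega+dt\wedge d\theta$ is symplectic on $P\times[-1,1]$. The fibers have positive genus, so their tangent planes can be $C^0$-approximated by both positive and negative contact structures \cite{ET}. Hence both boundary components are weakly convex.

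On each side, attach a Weinstein $2$-handle along a Legendrian knot isotopic to $\gamma$. Let $S$ be the result, with boundary components $Y^-$ and $Y^+$. The map to $BG$ extends over $S$.

We claim that $\omega$ is exact on $Y^\pm$. The surgery slope has degree $\pm1$ under $\theta$, so it has infinite order in the homology of the complement of $\gamma$. By the Mayer--Vietoris sequence, every class in $H_2(Y^\pm;\R)$ is represented in that complement. The form $\Omega$ vanishes on such classes, which proves the claim. By Fact~\ref{fact:exact}, we can make $Y^-$ and $Y^+$ convex. Note that $\pi_1(Y^\pm)$ surjects onto $\pi_1(S)$, and hence onto $G$.

By construction, $Y^+$ and $-Y^-$, with the $\spinc$ structures coming from $S$, are $\spinc$ bordant to $(Y,\s)$ over $BG$. Choose connected bordisms $A^-$ from $Y$ to $-Y^-$, and $A^+$ from $Y^+$ to $Y$. Set $A=A^-\cup S\cup A^+$. We modify $A^\pm$ in three ways.

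First, every class in $H_4(BG;\Z)$ is represented by a closed, oriented $4$-manifold, and such a manifold is $\spinc$. By a connected sum in $A^+$, we arrange that $A\cup-(Y\times[0,1])$ represents zero in $H_4(BG;\Z)$.

Second, by surgeries on loops we make $\pi_1(A^\pm)\to G$ isomorphisms. These surgeries preserve the homology class, and the $\spinc$ structure extends over their traces. The surjectivity statements above and van Kampen's theorem show that $\pi_1(A)$ is a quotient of $\pi_1(A^-)$. So $\pi_1(A)\to G$ is an isomorphism.

Third, Fact~\ref{fact:kreck} now shows that $A$ is stably diffeomorphic to $Y\times[0,1]$. After stabilizing $A^+$, the manifold $A$ is itself a stabilization of $Y\times[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
Choose a smooth structure and a $\spinc$ structure on $M$, using Facts~\ref{fact:quinn} and~\ref{fact:spinc}. Cut $M$ along regular levels of a proper function. This gives a locally finite family of disjoint, closed, connected hypersurfaces $Y_i$, which divide $M$ into compact connected pieces.

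Replace a collar of each $Y_i$ by the manifold $A_i\supset S_i$ from Proposition~\ref{prop:collar}. The resulting manifold $M'$ is the connected sum of $M$ with a locally finite family of copies of $\CP^2$ and $\CPbar$. It has a $\spinc$ structure that is canonical on every $S_i$.

Let $W_j$ be the components of the complement in $M'$ of the interiors of the $S_i$. Each is compact and connected, with non-empty boundary. The contact forms on $\del S_i$ satisfy the hypothesis of Theorem~\ref{thm:cap} for $W_j$. Let $V_j$ be the concave filling given by that theorem, and glue:
\[
X=\bigcup_iS_i\;\cup\;\bigcup_jV_j .
\]
This is a symplectic manifold, and it satisfies (ii).

Take a finite collection of the $V_j$, together with all the $S_i$ adjacent to them. The union is a compact domain whose boundary consists of boundary components of some of the $S_i$, so it is convex. Connected domains of this form exhaust $X$. This proves (i).

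For (iii), let $\mathcal P\subset M$ be the closed discrete set at which the connected sums in (ii) are taken. Exhaust $M$ by compact sets $K_n$ whose complements have no relatively compact components. Join each point of $\mathcal P$ to infinity by a proper ray, which avoids $K_n$ whenever the point does. These rays form a locally finite family, and by general position they are embedded and disjoint. Thicken them to a locally finite family of disjoint closed half-spaces, which contain the points of $\mathcal P$ in their interiors. The complement of these half-spaces is diffeomorphic to $M$. By (ii), it is homeomorphic to an open subset of $X$.
\end{proof}

\subsection{An obstruction}
Let $K$ be the untwisted positive Whitehead double of the right-handed trefoil. Let $\Tr(K)$ be the result of attaching a $0$-framed $2$-handle to $B^4$ along $K$. We use two well-known properties of this knot.

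First, $K$ has Alexander polynomial one, so it is topologically slice \cite[Section 11.7]{FQ}. Hence $\Tr(K)$ embeds topologically in $\R^4$, with bicollared boundary. Composing with a reflection, so does $-\Tr(K)$. Second, $K$ has a Legendrian representative with Thurston--Bennequin number $1$; see \cite{Rudolph}.

\begin{proposition}\label{prop:obstruction}
Let $D$ be a compact, connected symplectic $4$-manifold with non-empty convex boundary. Then $-\Tr(K)$ has no smooth embedding in $D$.
\end{proposition}

\begin{proof}
Let $J$ be obtained from $B^4$ by attaching Weinstein handles along $K$, with framing $0$, and along a meridian of $K$, with framing $-2$. Then $J$ contains $\Tr(K)$, and $b^+(J)=1$. The generator $x$ of $H_2(\Tr(K))$ has a dual class $y\in H_2(J)$, with $x\cdot y=1$.

Join two copies of $J$ to $D$ by Weinstein $1$-handles. By Fact~\ref{fact:close}, the result embeds in a closed, connected symplectic manifold $Z$, and $b^+(Z)\geq2$. By Taubes' theorem \cite{TaubesSW}, $Z$ has a non-zero Seiberg--Witten invariant.

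Suppose that $-\Tr(K)$ embeds in $D$, and let $x'$ be the generator of its second homology. Join it to $\Tr(K)\subset J$ along an arc in $Z$. We obtain an embedding of $\Tr(K)\natural-\Tr(K)$. The connected sum of $K$ with its reversed mirror image is smoothly slice. A slice disk, a band and the cores of the two handles therefore form a smooth sphere in $Z$, in one of the classes $x\pm x'$. This sphere has square zero. It is rationally essential, because $(x\pm x')\cdot y=1$. By \cite[Lemma 5.1]{FS}, such a sphere forces all the Seiberg--Witten invariants of $Z$ to vanish. This is a contradiction.
\end{proof}

\subsection{Exotic smoothings}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Orient $M$. Let $M_0$ be the smoothing obtained by viewing $M$ as an open subset of the manifold $X$ in Theorem~\ref{thm:embed}. Every compact subset of $M_0$ lies in a compact domain with convex boundary. By Proposition~\ref{prop:obstruction}, $-\Tr(K)$ does not embed smoothly in $M_0$.

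Call an end of a smooth $4$-manifold \emph{large} if each of its neighborhoods contains smooth copies of both $\Tr(K)$ and $-\Tr(K)$. The number of large ends is a diffeomorphism invariant, and it does not depend on the orientation. For $M_0$ it is zero.

Let $1\leq k\leq e$. Choose disjoint smooth proper rays in $M_0$ going to $k$ different ends, and thicken them to disjoint closed half-spaces $B_1,\dots,B_k$. In the interior of each $B_i$, choose a locally finite sequence of disjoint balls. Embed $\Tr(K)$ and $-\Tr(K)$ topologically in these balls, alternately. The complement in $B_i$ of the interiors of these copies is a connected, non-compact manifold with boundary. By Fact~\ref{fact:quinn}, the smooth structures on the copies and on $\del B_i$ extend over $B_i$. Together with the structure of $M_0$ outside the $B_i$, this defines a smoothing $M_k$.

The $k$ chosen ends of $M_k$ are large. Every other end has a neighborhood disjoint from the $B_i$. That neighborhood is an open subset of $M_0$, so the end is not large. Thus $M_k$ has exactly $k$ large ends, and $M_0,M_1,\dots,M_e$ are pairwise non-diffeomorphic. Since an open manifold has at least one end, there are always at least two smoothings.
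\end{proof}

\section{Relation to inequalities for intersection forms}

The proof uses the intersection form only through the condition $b^+(Z)\geq2$. This is why no bound on the topology of $M$ is needed, in contrast with arguments based on the $10/8$ inequality or on \eqref{eq:kappa}. The cost is that our obstruction is not quantitative. It shows that $M_0$ contains no copy of $-\Tr(K)$, but it does not bound the number of disjoint copies once a single one has been inserted. Taylor's invariant \cite{Taylor} gives bounds of this kind under finiteness assumptions, and that is how it distinguishes infinitely many smoothings.

Two questions remain. Does every open $4$-manifold have infinitely many, or uncountably many, smooth structures? Does Theorem~\ref{thm:main} hold for non-orientable manifolds? For the second question our method would require a smoothing whose orientation double cover satisfies the conclusion of Proposition~\ref{prop:obstruction} for both orientations.

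\end{document}
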